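\documentclass[reqno, 11pt, a4paper]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue, urlcolor=blue]{hyperref}
\usepackage[text={33pc,605pt},centering]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\Pq}{\mathrm{P}_{0}^{\omega}}
\newcommand{\Eq}{\mathrm{E}_{0}^{\omega}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cH}{\mathcal{H}}
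\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cs}{c_{\mathrm{s}}}
\newcommand{\ga}{\vec{\gamma}}
\newcommand{\ind}{\mathbf{1}}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title[A short proof of the invariance principle for cyclic walks]{A short proof of the quenched invariance principle for cyclic random walks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{60K37, 60F17}
\keywords{Random walks in random environments, cycle decomposition, invariance principle, forward-backward martingales}

\begin{abstract}
  Deuschel, Slowik and Weng proved a quenched invariance principle for random walks on $\Z^d$ whose jump rates are sums of stationary ergodic weights on oriented cycles, under a $p$-$q$ moment condition with $1/p+1/q<2/d$. We give a short probabilistic proof of their theorem, which needs only $p=q=1$. The corrector is sublinear on a set of sites of positive density, and Doob's inequality, applied forwards and backwards in time, controls the excursions of the walk away from this set. No Sobolev inequality, iteration scheme or heat kernel bound is used. The result includes the random conductance model under first moment conditions in every dimension.
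\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

This paper concerns continuous-time random walks on $\Z^d$ whose jump rates are obtained by adding up random weights $w(\gamma)\geq 0$ of oriented cycles $\gamma$. The generator is
\[
  Lf(x)=\sum_y c(x,y)\bigl(f(y)-f(x)\bigr),
  \qquad
  c(x,y)=\sum_\gamma w(\gamma)\,\ind_{(x,y)\in\gamma}.
\]
It is a lattice analogue of a divergence form operator with non-symmetric coefficients. The walk preserves the counting measure but need not be reversible. If only cycles of length two carry weight, one obtains the random conductance model.

For ergodic, uniformly elliptic conductances, the quenched invariance principle (QIP) is due to Sidoravicius and Sznitman \cite{SS04}. For degenerate conductances one assumes $c\in L^p$ and $1/c\in L^q$. Biskup \cite{Bis11} treated $p=q=1$ in $d\leq 2$. In higher dimensions, Andres, Deuschel and Slowik \cite{ADS15} required $1/p+1/q<2/d$, and Bella and Sch\"affner \cite{BS20} weakened this to $1/p+1/q<2/(d-1)$.

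In the non-reversible case, Deuschel and K\"osters \cite{DK08} proved the QIP for uniformly elliptic walks with bounded cycles. Deuschel, Slowik and Weng \cite{DSW24} allowed unbounded cycles and degenerate weights, again with $1/p+1/q<2/d$. For doubly stochastic environments under an $\cH_{-1}$ condition, Kozma and T\'oth \cite{KT17} proved a central limit theorem in probability with respect to the environment. T\'oth extended it to degenerate rates \cite{Tot26}, and obtained a quenched version for elliptic rates under stronger integrability \cite{Tot18}.

The proofs in \cite{ADS15, BS20, DSW24} write the walk as a martingale plus a corrector $\chi$, and show that $\max_{|x|\leq n}|\chi(x)|=o(n)$. This is their hard step, and the source of the restriction on $p$ and $q$. In \cite{DSW24} it takes weighted Sobolev and Poincar\'e inequalities, an energy estimate for the non-symmetric generator, De Giorgi's iteration and a two-scale argument. An alternative for conductances, due to Biskup, Chen, Kumagai and Wang \cite{BCKW21}, relies on functional inequalities and heat kernel bounds.

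Our aim is to prove the theorem of \cite{DSW24} without any of these tools. We control the corrector only along the path of the walk, by combining two facts.
\begin{enumerate}[(a)]
\item The corrector is sublinear on a stationary set of \emph{good} sites of positive density. This follows from the ergodic theorem and Egorov's theorem.
\item The maximal change of the corrector between two successive visits to good sites has a finite second moment. Indeed, the corrector along the path is the sum of a forward and a backward martingale. The visits are stopping times in both directions of time, so Doob's inequality applies to both martingales on every excursion.
\end{enumerate}
By (b) and the Borel--Cantelli lemma, almost surely the largest such change up to time $t$ is $o(\sqrt t)$. Together with (a), this gives the QIP. Only first moments are used.

Most of the ingredients are known. The corrector method goes back to Kozlov \cite{Koz85}, among others. Our construction of $\chi$ is the usual resolvent argument, as in \cite[Section~3.1]{DSW24}, and Lemma~\ref{lem:drift} is a pointwise form of the $\cH_{-1}$ bound given there. Fact (a) is a variant of sublinearity on average, cf.\ \cite{SS04, BB07, Bis11}. Observing the walk on a good set is an idea of Biskup and Prescott \cite{BP07} and Mathieu \cite{Mat08}, who control the complement by percolation estimates. Ba and Mathieu \cite{BM15} used a time change to reach first moments for diffusions in periodic potentials. The forward-backward decomposition is due to Lyons and Zheng \cite{LZ88}; see \cite{Wu99, SVY00} for non-reversible versions and \cite{DOP21} for its use in annealed $p$-variation bounds. What we have not found in the literature is estimate (b), valid for an arbitrary stationary set of sites, and its combination with (a).

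\section{Model and Results}

\subsection{The model}

We keep the setting and most of the notation of \cite{DSW24}. Let $\N=\{1,2,\dots\}$, let $|\cdot|$ be the Euclidean norm, and put $\cN:=\{z\in\Z^d:|z|=1\}$. An oriented cycle of length $|\ga|=n\geq 2$ based at $x_0$ is a nearest-neighbour path $\ga=(x_0,\dots,x_n)$ with $x_n=x_0$ and $x_0,\dots,x_{n-1}$ distinct. We write $x\in\ga$ for its vertices and $(x,y)\in\ga$ for its oriented edges $(x_{j-1},x_j)$.

Fix a countable family $\Gamma_0$ of cycles based at $0$, and equip $\Omega:=[0,\infty)^{\Gamma_0\times\Z^d}$ with the product $\sigma$-algebra $\cF$. The coordinate $\omega_{\ga}(b)$ is the weight of the translated cycle $b+\ga$. Space shifts act by $(\tau_x\omega)_{\ga}(b):=\omega_{\ga}(x+b)$. Let $\PP$ be a probability measure on $\Omega$, with expectation $\EE$.

\begin{assumption}\label{ass:P}
  The measure $\PP$ is invariant and ergodic under $(\tau_x)_{x\in\Z^d}$.
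\end{assumption}

The jump rates and their symmetric part are
\[
  c^\omega(x,y):=\sum_{\ga,b}\omega_{\ga}(b)\,\ind_{(x,y)\in b+\ga},
  \qquad
  \cs^\omega(x,y):=\tfrac12\bigl(c^\omega(x,y)+c^\omega(y,x)\bigr),
\]
where $(\ga,b)$ always ranges over $\Gamma_0\times\Z^d$. They satisfy $c^{\tau_z\omega}(x,y)=c^\omega(x+z,y+z)$. A cycle through $x$ enters $x$ once and leaves it once, so
\begin{equation}\label{eq:ds}
  \mu^\omega(x):=\sum_y c^\omega(x,y)=\sum_y c^\omega(y,x).
\end{equation}
We also set
\[
  \mu^{(2),\omega}(x):=\sum_{\ga,b}\omega_{\ga}(b)\,|\ga|^2\,\ind_{x\in b+\ga},
  \qquad
  \nu^\omega(x):=\sum_{z\in\cN}\frac{1}{\cs^\omega(x,x+z)},
\]
and write $\mu$, $\mu^{(2)}$, $\nu$ for the values at $x=0$, viewed as functions on $\Omega$. Note that $\mu\leq\mu^{(2)}$. Under $\Pq$, with expectation $\Eq$, the process $X=(X_t)_{t\geq0}$ is the right-continuous Markov chain that starts at $0$ and jumps from $x$ to $y$ at rate $c^\omega(x,y)$.

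\subsection{Results}

\begin{definition}[QFCLT]
  A process $Y$ satisfies the \emph{quenched functional central limit theorem} with covariance matrix $\Sigma^2$ if the following holds for $\PP$-a.e.\ $\omega$. For every $T>0$, the law of $(n^{-1}Y_{n^2t})_{t\leq T}$ under $\Pq$ converges weakly on the Skorohod space $D([0,T],\R^d)$, as $n\to\infty$, to the law of a Brownian motion with covariance matrix $\Sigma^2$.
\end{definition}

\begin{assumption}\label{ass:moment}
  $\EE[\mu^{(2)}]<\infty$ and $\EE[\nu]<\infty$.
\end{assumption}

\begin{theorem}[QFCLT]\label{thm:main}
  Let $d\geq 2$. Under Assumptions~\ref{ass:P} and~\ref{ass:moment}, the walk $X$ satisfies the QFCLT, and its covariance matrix $\Sigma^2$ is deterministic and non-degenerate.
\end{theorem}

\begin{remark}
  In \cite[Theorem~2.6]{DSW24} the same conclusion is obtained under Assumption~\ref{ass:P} when $\mu^{(2)}\in L^p(\PP)$ and $\nu\in L^q(\PP)$ for some $p,q\in(1,\infty]$ with $1/p+1/q<2/d$. These conditions imply Assumption~\ref{ass:moment}.

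  For the random conductance model, Assumption~\ref{ass:moment} says that the conductances and their inverses are integrable. This has been expected to be the optimal condition, see \cite[Section~3.1]{And25}, but we know of no earlier proof of its sufficiency in $d\geq3$. Moments of order less than one do not suffice \cite{BBT16}. Under first moments the corrector need not be sublinear everywhere \cite{BCKW21}.
\end{remark}

\section{Quenched invariance principle}

Assumptions~\ref{ass:P} and~\ref{ass:moment} are in force from now on. In particular, almost surely $0<\cs^\omega<\infty$ on all edges. We use without comment that a property of $\PP$-a.e.\ $\omega$ holds almost surely for all the translates $\tau_x\omega$ at once.

Let $\bP(d\omega,dX):=\PP(d\omega)\,\Pq(dX)$ be the annealed law, with expectation $\bE$ and filtration $\cF_t:=\sigma(\omega,X_s:s\leq t)$. Define $\bP^*$ in the same way for the \emph{adjoint walk}, which jumps from $x$ to $y$ at rate $c^\omega(y,x)$. The environment seen from the walker and the time shift are
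\[
  \eta_t:=\tau_{X_t}\omega,
  \qquad
  \theta(\omega,X):=\bigl(\eta_1,(X_{1+t}-X_1)_{t\geq0}\bigr).
\]
Observed at the jump times of $X$, the environment is a Markov chain with transition operator $Q\varphi(\omega):=\mu(\omega)^{-1}\sum_{z\in\cN}c^\omega(0,z)\varphi(\tau_z\omega)$. By stationarity and \eqref{eq:ds},
\begin{equation}\label{eq:Qinv}
  \EE[\mu\,Q\varphi]=\EE\Bigl[\sum_{z\in\cN}c^\omega(-z,0)\,\varphi(\omega)\Bigr]=\EE[\mu\,\varphi]
\end{equation}
for all bounded measurable $\varphi$. The next proposition collects standard facts.

\begin{prop}\label{prop:env}
  \begin{enumerate}[(i)]
  \item Almost surely, neither the walk nor the adjoint walk explodes.
  \item Fix $T>0$, and put $\hat\omega:=\eta_T$ and $\hat X_t:=X_{(T-t)-}-X_T$ for $t\in[0,T]$, where $X_{0-}:=0$. The law of $(\hat\omega,\hat X)$ under $\bP$ is the law of $(\omega,(X_t)_{t\leq T})$ under $\bP^*$.
  \item The shift $\theta$ preserves $\bP$ and is ergodic.
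  \end{enumerate}
\end{prop}

\begin{proof}
  (i) Sample $\omega$ from $\mu\PP/\EE[\mu]$, which is equivalent to $\PP$. By \eqref{eq:Qinv}, the mean holding times $1/\mu$ along the jump chain form a stationary sequence of positive random variables. By Poincar\'e recurrence their sum is almost surely infinite, which excludes explosion. The same argument applies to the adjoint walk.

  (ii) Fix $\omega$ and a path $0=x_0,\dots,x_k$. On the event that the walk follows exactly this path during $[0,T]$, its jump times have the Lebesgue density
  \[
    \prod_{j=1}^k c^\omega(x_{j-1},x_j)\,\exp\Bigl(-\int_0^T\mu^\omega(X_s)\,ds\Bigr).
  \]
  By \eqref{eq:ds}, this is also the density of the reversed trajectory for the adjoint walk in the environment $\tau_{x_k}\omega$. Now integrate over $\omega$, use that $\tau_{x_k}$ preserves $\PP$, and sum over all paths.

  (iii) By (ii), $\eta_t$ has law $\PP$ for every $t$. The Markov property then shows that $\theta$ preserves $\bP$. Let $F=F\circ\theta$ be bounded, and put $f(\omega):=\Eq[F]$. Then $f(\eta_k)=\bE[F\,|\,\cF_k]\to F$ in $L^1(\bP)$, while $\bE|F-f(\eta_k)|$ does not depend on the integer $k\geq 0$. Hence $F=f(\eta_0)=f(\eta_1)$ almost surely. It follows that, almost surely, $f(\tau_x\omega)=f(\tau_y\omega)$ whenever $c^\omega(x,y)>0$. Every edge has a positive rate in at least one direction. So $f$ is invariant under space shifts, and $F$ is constant.
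\end{proof}

\subsection{Corrector construction and harmonic coordinates}

Let $\cH$ be the Hilbert space of measurable fields $g\colon\Omega\times\cN\to\R^d$ such that, almost surely,
\[
  g(\tau_z\omega,-z)=-g(\omega,z),
  \qquad\text{and}\qquad
  \|g\|^2:=\EE\Bigl[\sum_{z\in\cN}\cs^\omega(0,z)\,|g(\omega,z)|^2\Bigr]<\infty.
\]
Its inner product is denoted by $(\cdot,\cdot)_{\cH}$. The substitution $(\omega,z)\mapsto(\tau_z\omega,-z)$ shows that $\cs^\omega(0,z)$ may be replaced in $\|g\|^2$ by $c^\omega(0,z)$ or by $c^\omega(z,0)$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:CS}
  \EE\Bigl[\sum_{z}c^\omega(0,z)|g(\omega,z)|\Bigr]\leq\EE[\mu]^{1/2}\|g\|,
  \qquad
  \EE\Bigl[\sum_{z}|g(\omega,z)|\Bigr]\leq\EE[\nu]^{1/2}\|g\|.
\end{equation}
For bounded measurable $\varphi\colon\Omega\to\R^d$ put $D\varphi(\omega,x):=\varphi(\tau_x\omega)-\varphi(\omega)$. Restricted to $x\in\cN$, this field belongs to $\cH$.

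The cycles allow us to write the \emph{local drift} $V(\omega):=\sum_{z\in\cN}c^\omega(0,z)\,z$ as a divergence.

\begin{lemma}[Local drift]\label{lem:drift}
  There is $h\in\cH$ such that
  \begin{equation}\label{eq:drift}
    V(\omega)=2\sum_{z\in\cN}\cs^\omega(0,z)\,h(\omega,z).
  \end{equation}
\end{lemma}

\begin{proof}
  Define
  \[
    J^\omega(x,y):=\sum_{\ga,b}\omega_{\ga}(b)\,\ind_{(x,y)\in b+\ga}\,(y-b),
    \qquad
    h(\omega,z):=\frac{J^\omega(0,z)-J^\omega(z,0)}{2\cs^\omega(0,z)}.
  \]
  The sum converges absolutely, because $|y-b|\leq|\ga|$ in each term. Since $J^{\tau_z\omega}(x,y)=J^\omega(x+z,y+z)$, we have $h(\tau_z\omega,-z)=-h(\omega,z)$. A cycle $b+\ga$ that leaves $0$ along $(0,z)$ contributes $\omega_{\ga}(b)(z-b)$ to $\sum_yJ^\omega(0,y)$ and $\omega_{\ga}(b)(-b)$ to $\sum_yJ^\omega(y,0)$. The difference is its contribution to $V$, which proves \eqref{eq:drift}.

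  Finally, $h(\omega,z)$ is an average of vectors of length at most $|\ga|$, with weights $\omega_{\ga}(b)$ of total mass $2\cs^\omega(0,z)$. Jensen's inequality gives
  \[
    2\cs^\omega(0,z)\,|h(\omega,z)|^2\leq\sum_{\ga,b}\omega_{\ga}(b)\,|\ga|^2\bigl(\ind_{(0,z)\in b+\ga}+\ind_{(z,0)\in b+\ga}\bigr).
  \]
  Summing over $z$, we get $\|h\|^2\leq\EE[\mu^{(2)}]$.
\end{proof}

\begin{lemma}[Corrector]\label{lem:corrector}
  There is a field $\chi\colon\Omega\times\Z^d\to\R^d$ with the following properties.
  \begin{enumerate}[(i)]
  \item There are bounded functions $\phi_k$ such that $D\phi_k(\cdot,x)\to\chi(\cdot,x)$ in $L^1(\PP)$ for every $x$. In particular, $\EE[\chi(\cdot,x)]=0$, and almost surely $\chi$ has the cocycle property
    \begin{equation}\label{eq:cocycle}
      \chi(\omega,x+y)=\chi(\omega,x)+\chi(\tau_x\omega,y),\qquad x,y\in\Z^d.
    \end{equation}
  \item The restriction of $\chi$ to $\Omega\times\cN$ lies in $\cH$, and $\sum_{z\in\cN}c^\omega(0,z)\chi(\omega,z)=V(\omega)$ almost surely.
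  \end{enumerate}
\end{lemma}

\begin{proof}
  Let $\lambda>0$. Since $|V|\leq\mu$, the function $\varphi_\lambda:=-\sum_{k\geq0}(1+\lambda)^{-k-1}Q^k(V/\mu)$ is bounded. It solves
  \begin{equation}\label{eq:resolvent}
    \sum_{z\in\cN}c^\omega(0,z)\,D\varphi_\lambda(\omega,z)-\lambda\mu\varphi_\lambda=V.
  \end{equation}
  Take the scalar product with $-\varphi_\lambda$ and integrate. On the left, use the identity $-2a\cdot(a'-a)=|a'-a|^2+|a|^2-|a'|^2$ and apply \eqref{eq:Qinv} to $|\varphi_\lambda|^2$. On the right, use \eqref{eq:drift} and the substitution $(\omega,z)\mapsto(\tau_z\omega,-z)$. The result is
  \[
    \tfrac12\|D\varphi_\lambda\|^2+\lambda\,\EE\bigl[\mu|\varphi_\lambda|^2\bigr]
    =-\EE[\varphi_\lambda\cdot V]
    =(D\varphi_\lambda,h)_{\cH}
    \leq\tfrac14\|D\varphi_\lambda\|^2+\|h\|^2.
  \]
  Hence $\|D\varphi_\lambda\|\leq2\|h\|$ and $\EE|\lambda\mu\varphi_\lambda|\leq(\lambda\EE[\mu])^{1/2}\|h\|$. Along some sequence $\lambda\downarrow0$, the fields $D\varphi_\lambda$ therefore converge weakly to some $\chi\in\cH$. By \eqref{eq:CS}, the linear map $g\mapsto\sum_zc^\omega(0,z)g(\omega,z)$ from $\cH$ to $L^1(\PP)$ is bounded, hence weakly continuous. Passing to the limit in \eqref{eq:resolvent} gives (ii).

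  The weak closure of a linear subspace equals its norm closure. So there are bounded $\phi_k$ with $\|D\phi_k-\chi\|\to0$, and by \eqref{eq:CS}, $D\phi_k(\cdot,z)\to\chi(\cdot,z)$ in $L^1(\PP)$ for $z\in\cN$. Telescoping along a path from $0$ to $x$ shows that $D\phi_k(\cdot,x)$ converges in $L^1(\PP)$ for every $x\in\Z^d$. We define $\chi(\cdot,x)$ to be the limit.
\end{proof}

The \emph{harmonic coordinates} are $\Phi(\omega,x):=x-\chi(\omega,x)$. They also have the cocycle property, their restriction to $\Omega\times\cN$ lies in $\cH$, and $\sum_zc^\omega(0,z)\Phi(\omega,z)=0$.

\subsection{Properties of the corrector and the martingale}

For $g\in\cH$, consider the compensated sum over the jump times of $X$,
\begin{equation}\label{eq:Mg}
  M^g_t:=\sum_{s\leq t}g(\eta_{s-},X_s-X_{s-})-\int_0^t\sum_{z\in\cN}c^{\eta_s}(0,z)\,g(\eta_s,z)\,ds.
\end{equation}
Jumps by $z$ occur at rate $c^{\eta_{s-}}(0,z)$. Thus $M^g$ is a local martingale with predictable covariation
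\begin{equation}\label{eq:bracket}
  \langle M^g\rangle_t=\int_0^t\sum_{z\in\cN}c^{\eta_s}(0,z)\,g(\eta_s,z)\,g(\eta_s,z)^{\top}\,ds.
\end{equation}
As $\eta_s$ has law $\PP$, the trace of \eqref{eq:bracket} has mean $t\|g\|^2$. So $M^g$ is a square-integrable martingale under $\bP$, and under $\Pq$ for $\PP$-a.e.\ $\omega$, and
\begin{equation}\label{eq:isometry}
  \bE\bigl[|M^g_t|^2\bigr]=t\,\|g\|^2.
\end{equation}
Write $X_t=M_t+\chi_t$ with $M_t:=\Phi(\omega,X_t)$ and $\chi_t:=\chi(\omega,X_t)$. For a cocycle the sum in \eqref{eq:Mg} telescopes, so Lemma~\ref{lem:corrector} yields
\begin{equation}\label{eq:decomp}
  M_t=M^\Phi_t,
  \qquad
  \chi_t=M^\chi_t+\int_0^tV(\eta_s)\,ds.
\end{equation}

\begin{lemma}\label{lem:main}
  \begin{enumerate}[(i)]
  \item There is $A\in\cF$ with $\PP[A]>0$ such that, for $\PP$-a.e.\ $\omega$ and every $\varepsilon>0$, there is $K<\infty$ with
    \begin{equation}\label{eq:good}
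      |\chi(\omega,x)|\leq\varepsilon|x|+K\qquad\text{whenever }\tau_x\omega\in A.
    \end{equation}
  \item The martingale $M$ satisfies the QFCLT with the non-degenerate covariance matrix
    \[
      \Sigma^2:=\EE\Bigl[\sum_{z\in\cN}\cs^\omega(0,z)\,\Phi(\omega,z)\,\Phi(\omega,z)^{\top}\Bigr].
    \]
  \item For $\PP$-a.e.\ $\omega$ and every $T>0$, $\;n^{-1}\sup_{t\leq n^2T}|\chi_t|\to0$ in $\Pq$-probability.
  \end{enumerate}
\end{lemma}

We prove the three statements in turn.

\subsubsection{Sublinearity on the good sites}

We use the multiparameter ergodic theorem \cite[Chapter~6, Theorem~2.8]{Kre85}. For a probability-preserving action of $\Z^j$, ergodic or not, the averages of an integrable function $f$ over the cubes $\{-n,\dots,n\}^j$ converge almost surely, and the limit has the same mean as $f$.

\begin{proof}[Proof of Lemma~\ref{lem:main}-(i)]
  Let $B_j(n):=\{-n,\dots,n\}^j\times\{0\}^{d-j}$ and $B(n):=B_d(n)$. We first show that
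  \[
    S_n(\omega):=\frac{1}{n|B(n)|}\sum_{y\in B(n)}|\chi(\omega,y)|\longrightarrow0\qquad\PP\text{-a.s.}
  \]
  For bounded $\phi$, put $f:=\sum_{z\in\cN}|(\chi-D\phi)(\cdot,z)|$. Join $0$ to $y\in B(n)$ by changing one coordinate after another. The cocycle property of $\chi-D\phi$ gives
  \[
    |\chi(\omega,y)|\leq2\|\phi\|_\infty+\sum_{j=1}^d\sum_{l=-n}^nf\bigl(\tau_{(y_1,\dots,y_{j-1},l,0,\dots,0)}\omega\bigr).
  \]
  Averaging over $y$ and using $2n+1\leq 3n$, we obtain
  \[
    S_n(\omega)\leq\frac{2\|\phi\|_\infty}{n}+3\sum_{j=1}^d\frac{1}{|B_j(n)|}\sum_{x\in B_j(n)}f(\tau_x\omega).
  \]
  By the ergodic theorem, $\EE[\limsup_nS_n]\leq3d\,\EE[f]$. By Lemma~\ref{lem:corrector}-(i), $\EE[f]$ can be made arbitrarily small. Hence $S_n\to0$ almost surely.

  Egorov's theorem now provides $A\in\cF$ with $\PP[A]>0$ and $\sup_AS_n\to0$. Let $x\neq0$ satisfy $\tau_x\omega\in A$, and put $n:=\max_i|x_i|\leq|x|$. Average the identity $\chi(\omega,x)=\chi(\omega,x+y)-\chi(\tau_x\omega,y)$ over $y\in B(n)$. Since $x+B(n)\subset B(2n)$ and $|B(2n)|\leq2^d|B(n)|$,
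  \[
    \frac{|\chi(\omega,x)|}{n}\leq2^{d+1}S_{2n}(\omega)+\sup_AS_n.
  \]
  The right-hand side tends to $0$ as $n\to\infty$, and \eqref{eq:good} follows.
\end{proof}

\subsubsection{Martingale QFCLT}

We use the martingale functional central limit theorem \cite[Theorem~VIII.3.22]{JS03}. Let $N^{n}$ be c\`adl\`ag square-integrable martingales in $\R^d$ starting at $0$, and let $\Sigma^2$ be a deterministic matrix. Suppose that, for all $t,\varepsilon>0$, $\langle N^n\rangle_t\to t\Sigma^2$ in probability, and that the compensator of $\sum_{s\leq t}|\Delta N^n_s|^2\ind_{|\Delta N^n_s|>\varepsilon}$ tends to $0$ in probability. Then $N^n$ converges in law, in the Skorohod topology, to a Brownian motion with covariance matrix $\Sigma^2$.

\begin{proof}[Proof of Lemma~\ref{lem:main}-(ii)]
  Let $f\in L^1(\PP)$. By Proposition~\ref{prop:env}-(iii) and Birkhoff's theorem, applied to $\int_0^1f^{\pm}(\eta_s)\,ds$,
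  \begin{equation}\label{eq:birkhoff}
    \frac1{n^2}\int_0^{n^2t}f(\eta_s)\,ds\longrightarrow t\,\EE[f]\qquad\text{for all }t>0.
  \end{equation}
  This holds $\bP$-a.s., hence $\Pq$-a.s.\ for $\PP$-a.e.\ $\omega$. Let $N^n_t:=n^{-1}M_{n^2t}$. As in the norm of $\cH$, we may replace $\cs$ by $c$ in the definition of $\Sigma^2$. So \eqref{eq:bracket} and \eqref{eq:birkhoff} give $\langle N^n\rangle_t\to t\Sigma^2$. For $K\in\N$ and $n\geq K/\varepsilon$, the compensator in the second condition is at most the left-hand side of \eqref{eq:birkhoff} for the function
  \[
    f_K(\omega):=\sum_{z\in\cN}c^\omega(0,z)\,|\Phi(\omega,z)|^2\,\ind_{|\Phi(\omega,z)|>K}.
  \]
  Since $\EE[f_K]\to0$ as $K\to\infty$, that condition holds too.

  Finally, $\EE[\Phi(\cdot,z)]=z$ by Lemma~\ref{lem:corrector}-(i). For $v\in\R^d$, the Cauchy--Schwarz inequality gives
  \[
    2|v|^2=\sum_{z\in\cN}\bigl(\EE[v\cdot\Phi(\cdot,z)]\bigr)^2\leq\EE[\nu]\;v\cdot\Sigma^2v,
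  \]
  so $\Sigma^2$ is non-degenerate.
\end{proof}

\subsubsection{Vanishing corrector}

The following estimate takes the place of the maximal inequality for harmonic functions in \cite{DSW24}. It is proved in Section~\ref{sec:max}.

\begin{prop}[Maximal inequality for excursions]\label{prop:max}
  Let $A\in\cF$ satisfy $\PP[A]>0$, and define
  \[
    R:=\inf\{k\in\N:\eta_k\in A\},
    \qquad
    Z:=\ind_A(\omega)\sup_{0\leq t\leq R}|\chi_t|.
  \]
  Then $R<\infty$ $\bP$-a.s., and $\bE[Z^2]\leq32\bigl(\|\chi-h\|^2+\|h\|^2\bigr)$.
\end{prop}

By \eqref{eq:cocycle} we have $\chi_t\circ\theta^k=\chi_{k+t}-\chi_k$. So if $\eta_k\in A$, then $Z\circ\theta^k$ is the largest value of $|\chi_s-\chi_k|$ for $s$ between $k$ and the next integer time at which $\eta$ is in $A$.

\begin{proof}[Proof of Lemma~\ref{lem:main}-(iii)]
  Take $A$ from part (i). Since $\theta$ preserves $\bP$,
  \[
    \sum_{k\geq1}\bP\bigl[Z\circ\theta^k>\varepsilon\sqrt k\,\bigr]\leq\varepsilon^{-2}\,\bE[Z^2]<\infty
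  \]
  for every $\varepsilon>0$. By the Borel--Cantelli lemma, $Z\circ\theta^k=o(\sqrt k)$ $\bP$-a.s.

  Hence, for $\bP$-a.e.\ $(\omega,X)$ and every $\varepsilon\in(0,1/2)$, we can choose $K<\infty$ such that \eqref{eq:good} holds, $Z\circ\theta^k\leq\varepsilon\sqrt k+K$ for all $k$, and $|\chi_s|\leq K$ for $s\leq R$. For $s>R$, let $k$ be the largest integer with $k\leq s$ and $\eta_k\in A$. Then \eqref{eq:good} applies at $x=X_k=M_k+\chi_k$, and
  \[
    |\chi_s|\leq|\chi_k|+Z\circ\theta^k\leq\varepsilon\bigl(|M_k|+|\chi_k|+\sqrt k\,\bigr)+2K.
  \]
  The supremum of $|\chi_s|$ over $s\leq t$ is finite by non-explosion. We may therefore absorb the term $\varepsilon|\chi_k|$, which gives
  \[
    \sup_{s\leq t}|\chi_s|\leq2\varepsilon\Bigl(\sqrt t+\sup_{s\leq t}|M_s|\Bigr)+4K\qquad\text{for all }t>0.
  \]
  As $\varepsilon$ is arbitrary,
  \[
    \lim_{t\to\infty}\frac{\sup_{s\leq t}|\chi_s|}{\sqrt t+\sup_{s\leq t}|M_s|}=0.
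  \]
  This holds $\bP$-a.s., hence $\Pq$-a.s.\ for $\PP$-a.e.\ $\omega$. By part (ii), the random variables $n^{-1}\sup_{s\leq n^2T}|M_s|$ are tight under $\Pq$. Taking $t=n^2T$ finishes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  We have $n^{-1}X_{n^2t}=n^{-1}M_{n^2t}+n^{-1}\chi_{n^2t}$. For $\PP$-a.e.\ $\omega$, the first term converges in law under $\Pq$ to a Brownian motion with covariance matrix $\Sigma^2$, by Lemma~\ref{lem:main}-(ii). The second term tends to $0$ in probability, uniformly on $[0,T]$, by Lemma~\ref{lem:main}-(iii).
\end{proof}

\begin{remark}
  The cycles enter the proof only through \eqref{eq:ds} and Lemma~\ref{lem:drift}. The QFCLT therefore holds for all stationary ergodic nearest-neighbour rates that satisfy \eqref{eq:ds}, $\EE[\mu+\nu]<\infty$, and \eqref{eq:drift} for some $h\in\cH$. This covers the setting of \cite{Tot26}. There $c^\omega(0,y)-\cs^\omega(0,y)=\sum_{z\in\cN}\Theta_{y,z}(\omega)$ for a stream tensor with $\Theta_{y,-z}\circ\tau_z=-\Theta_{y,z}$ and $\EE[\Theta_{y,z}^2/\cs^\omega(0,z)]<\infty$, and one can take $2h(\omega,z)=z+\cs^\omega(0,z)^{-1}\sum_{y\in\cN}\Theta_{y,z}(\omega)\,y$.
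\end{remark}

\section{Maximal inequality for excursions}\label{sec:max}

It remains to prove Proposition~\ref{prop:max}. Fix $T\in\N$, and discard the null event that $X$ jumps at an integer time. Let $(\hat\omega,\hat X)$ be the reversed pair of Proposition~\ref{prop:env}-(ii). Its environment process is $\hat\eta_t:=\tau_{\hat X_t}\hat\omega=\eta_{(T-t)-}$. For $t\in[0,T]$ put
\[
  \hat M_t:=\sum_{s\leq t}h(\hat\eta_{s-},\hat X_s-\hat X_{s-})-\int_0^t\sum_{z\in\cN}c^{\hat\eta_s}(z,0)\,h(\hat\eta_s,z)\,ds,
\]
and $\hat M_{0-}:=0$. This is \eqref{eq:Mg} for the adjoint walk and $g=h$. So under $\bP$ it is a martingale in the filtration $\hat\cF_t:=\sigma(\hat\omega,\hat X_s:s\leq t)$, and $\bE[|\hat M_T|^2]=T\|h\|^2$.

\begin{lemma}[Forward-backward decomposition]\label{lem:fb}
  $\bP$-almost surely, for all $t\in[0,T]$,
  \[
    \chi_t=M^{\chi-h}_t+\hat M_{(T-t)-}-\hat M_T.
  \]
\end{lemma}

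\begin{proof}
  A jump of $X$ by $z$ at time $s$ is a jump of $\hat X$ by $-z$ at time $T-s$. It contributes $h(\eta_{s-},z)$ to $M^h$ and $h(\eta_s,-z)=-h(\eta_{s-},z)$ to $\hat M$. The jumps therefore cancel in the sum
  \[
    M^h_t+\bigl(\hat M_T-\hat M_{(T-t)-}\bigr)
    =-\int_0^t\sum_{z\in\cN}\bigl(c^{\eta_s}(0,z)+c^{\eta_s}(z,0)\bigr)h(\eta_s,z)\,ds.
  \]
  By \eqref{eq:drift} and \eqref{eq:decomp}, the right-hand side equals $-\int_0^tV(\eta_s)\,ds=M^\chi_t-\chi_t$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:max}]
  The time $R$ is almost surely finite because $\theta$ is ergodic. The integers $k\in(0,T)$ with $\eta_k\in A$ cut $[0,T]$ into a family $\cI$ of closed intervals. For a path $u$, write $\osc(u,I):=\sup_{s,t\in I}|u_t-u_s|$.

  Put $\sigma_0:=0$, and let $\sigma_j$ be the $j$-th cut point, or $T$ if there are fewer than $j$ cut points. These are $(\cF_t)$-stopping times, and $\sigma_T=T$. Let $N:=M^{\chi-h}$. We apply Doob's $L^2$ inequality to each of the martingales $N_{t\wedge\sigma_j}-N_{t\wedge\sigma_{j-1}}$, and then use the orthogonality of martingale increments and \eqref{eq:isometry}:
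  \begin{equation}\label{eq:forward}
    \bE\Bigl[\sum_{I\in\cI}\osc(N,I)^2\Bigr]
    \leq16\sum_{j=1}^{T}\bE\bigl[|N_{\sigma_j}-N_{\sigma_{j-1}}|^2\bigr]
    =16\,T\,\|\chi-h\|^2.
  \end{equation}
  For integers $k$ we have $\hat\eta_k=\eta_{T-k}$. Hence the reflected intervals $T-I$, $I\in\cI$, are exactly those obtained by cutting $[0,T]$ at the integers $k$ with $\hat\eta_k\in A$. In increasing order, these cut points are $(\hat\cF_t)$-stopping times. The same argument thus gives
  \begin{equation}\label{eq:backward}
    \bE\Bigl[\sum_{I\in\cI}\osc(\hat M,T-I)^2\Bigr]\leq16\,T\,\|h\|^2.
  \end{equation}
  By Lemma~\ref{lem:fb}, the path $t\mapsto\chi_t$ satisfies $\osc(\chi,I)\leq\osc(N,I)+\osc(\hat M,T-I)$. With $C:=32(\|\chi-h\|^2+\|h\|^2)$, the bounds \eqref{eq:forward} and \eqref{eq:backward} yield
  \[
    \bE\Bigl[\sum_{I\in\cI}\osc(\chi,I)^2\Bigr]\leq C\,T.
  \]

  Now let $0\leq k<T$ be an integer with $\eta_k\in A$ and $R\circ\theta^k\leq T-k$. Then $[k,k+R\circ\theta^k]$ belongs to $\cI$, and the oscillation of $\chi$ on it is at least $Z\circ\theta^k$. Different $k$ give different intervals, and $Z\circ\theta^k=0$ if $\eta_k\notin A$. Since $\theta$ preserves $\bP$,
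  \[
    \frac1T\sum_{m=1}^{T}\bE\bigl[Z^2\,\ind_{R\leq m}\bigr]
    =\frac1T\,\bE\Bigl[\sum_{k=0}^{T-1}\bigl(Z^2\,\ind_{R\leq T-k}\bigr)\circ\theta^k\Bigr]
    \leq C.
  \]
  By monotone convergence, the left-hand side tends to $\bE[Z^2]$ as $T\to\infty$.
\end{proof}

\end{document}
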